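\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\les}{\lesssim}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Critical well-posedness for the Zakharov system]{Local well-posedness of the 3d Zakharov system in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

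\begin{abstract}
We prove that the Zakharov system on $\R^3$ is locally well-posed for arbitrary data in the critical space $L^2\times H^{-1/2}\times H^{-3/2}$, with no symmetry or angular regularity. The difficulty is the logarithmic loss in the resonant interaction of high frequencies. To remove it we view the system as a Hartree type equation with a retarded potential and apply a localized $L^4$ argument, similar to that of \cite{clo}, to the temporal frequency. We also determine all $(s,l)$ for which the flow is analytic on $H^s\times H^l\times H^{l-1}$.
\end{abstract}

\maketitle

\section{Introduction}
We study the Cauchy problem for the Zakharov system:
\begin{equation}\label{Z}
\left\{\begin{array}{l}
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2\quad\mbox{in }\R^{1+3},\\
(u,n,\partial_tn)(0)=\bd=(u_0,n_0,n_1)\in\cH^{s,l}:=H^s\times H^l\times H^{l-1},
\end{array}\right.
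\end{equation}
where $u$ is complex-valued and $n$ is real-valued. It describes Langmuir waves in a plasma \cite{zak}. If $n_L$ is the free wave with data $(n_0,n_1)$, then
$$
n=n_L-\int_0^t|\nabla|\sin((t-t')|\nabla|)\,|u(t')|^2\,dt'.
$$
Thus \eqref{Z} is a Hartree type equation for $u$ whose potential is retarded.

The system has no exact scaling. However, $N=n+i|\nabla|^{-1}\partial_tn$ solves $i\partial_tN=|\nabla|N+|\nabla||u|^2$, and the term $|\nabla|N$ is of lower order on the Schr\"odinger time scale. Without it the system is invariant under $(u,N)\mapsto(\lam^{3/2}u,\lam^2N)(\lam^2t,\lam x)$, which preserves $L^2\times\dot H^{-1/2}$. For this reason $(s,l)=(0,-\frac12)$ is called the critical regularity \cite{gtv}.

The local theory goes back to \cite{ozts,boco,gtv}. In dimension two the lowest admissible regularity was reached in \cite{bhht}. In dimensions $d\ge4$ the critical space was treated in \cite{kats}, and Candy, Herr and Nakanishi \cite{chn} found the exact range of $(s,l)$. In dimension three Bejenaru and Herr \cite{behe} proved local well-posedness for $l>-\frac12$, $l\le s\le l+1$, $2s>l+\frac12$. Sanwal \cite{san} extended this to
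$$
l>-\tfrac12,\qquad \max\{l-1,\tfrac l2+\tfrac14\}<s<l+2;
$$
see also \cite{chwu} for parts of the boundary. These results come arbitrarily close to the critical point but exclude it. At that point Kato and Kinoshita \cite{kaki} obtained global well-posedness and scattering for small radial data in the homogeneous space. For recent work on long time behavior we refer to \cite{guna}, and for related quadratic equations to \cite{boch,bbc}.

To our knowledge, well-posedness of \eqref{Z} at the critical regularity has remained open for non-radial data, even for small data and short times. Our first theorem settles this problem. The spaces $X^0$, $Y^{-1/2}$ and the projection $P_{>K}$ are defined in Section \ref{sec-not}.

\begin{thm}\label{main}
Every point of $\cH^{0,-1/2}$ has a neighborhood $\mathcal U$ and a time $T\in(0,1]$ with the following properties. For $\bd\in\mathcal U$ the system \eqref{Z} has a solution
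$$
(u,n,\partial_tn)\in C([-T,T];\cH^{0,-1/2}),
$$
which is unique in the class $(u,n)\in X^0([-T,T])\times Y^{-1/2}([-T,T])$ and depends real-analytically on $\bd$. Moreover, there is $c>0$ such that for $R\ge1$ and dyadic $K$ one time $T(R,K)$ serves all data with
$$
\|\bd\|_{\cH^{0,-1/2}}<R,\qquad \|P_{>K}\bd\|_{\cH^{0,-1/2}}<cR^{-2}.
$$
\end{thm}

Here $nu$ is the limit, in the sense of distributions, of the products of the frequency truncations of $n$ and $u$.

The proof resembles the way in which Cho, Lee and Ozawa \cite{clo} treat the singular part of a Hartree potential. They cut the high-frequency waves into pieces as small as the Fourier support of the potential, use an improved $L^4$ estimate on each piece, and resum by orthogonality. (This device goes back to \cite{klta}.) In the resonant interaction of \eqref{Z} all three spatial frequencies may have the same size $\lam$, so nothing is small in $\xi$. But the \emph{temporal} frequency of the potential is only $O(\lam)$, while that of $u$ is about $\lam^2$. We therefore cut $u$ into temporal frequency bands of width $\lam$.

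On one band and for unit time there is no dispersion in the radial direction. This improves the $L_x^4L_t^2$ estimate of Kenig--Ruiz--Sogge \cite{krs} and Ruiz--Vega \cite{ruve}: within each unit cube the time integral can be moved outside (Lemma \ref{band}). The classical estimate would require a potential in $L_x^2L_t^\infty$, which a wave with $L^2$ data need not be. The improved one only requires the potential to be essentially frozen during the time $\lam^{-1}$ in which $u$ crosses a unit cube. For waves this follows from finite speed of propagation. The resonant interaction is then estimated by H\"older's inequality, with no sum over modulations or angles.

We note that sums over unit cubes are classical in local smoothing arguments \cite{kpv}, and that Strichartz estimates on thin shells were applied to the periodic Zakharov system in \cite{kns}.

The same estimates give the remaining boundary cases. Let us call $(s,l)$ \emph{admissible} if
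\begin{equation}\label{adm}
l\ge-\tfrac12,\qquad \max\{l-1,\tfrac l2+\tfrac14\}\le s\le l+2,\qquad (s,l)\ne(\tfrac32,-\tfrac12),\ (\tfrac32,\tfrac52).
\end{equation}
These are the conditions of \cite{chn} with $d=3$.

\begin{thm}\label{range}
{\rm (i)} Let $(s,l)$ be admissible and let $\mathcal U,T$ be as in Theorem \ref{main}. Then the solution map is real-analytic from $\mathcal U\cap\cH^{s,l}$ to $C([-T,T];\cH^{s,l})$.

{\rm (ii)} If $(s,l)$ is not admissible, then for no $T>0$ does the solution map for smooth data extend to a $C^2$ map from a neighborhood of $0$ in $\cH^{s,l}$ to $C([-T,T];\cH^{s,l})$.
\end{thm}

For $s\ge l+1$ we exchange spatial for temporal regularity, an idea taken from \cite{ozts,chn}. Part (ii) is a standard test of the second iterate, compare \cite{chn,san}. We include it to cover the two corners.

\begin{rem}
By Theorem \ref{range}, smooth solutions live as long as the critical ones. Hence the flow of Theorem \ref{main} is the unique continuous extension of the smooth flow, and it conserves $\|u\|_{L^2}$. All our results are local in time; we make no claim about scattering.
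\end{rem}

\section{Notation and function space}\label{sec-not}

\subsection{Notations}

\noindent(1) An unlabeled norm $\|\cdot\|$ is that of $L^2(\R^{1+3})$. We write $\partial=\nabla_{t,x}$ and $\Box=\partial_t^2-\Delta$. By $\Box^{-1}G$ we mean the solution of $\Box\phi=G$ with zero data at $t=0$. Functions are expanded in $e^{i(x\cdot\xi-t\tau)}$, so $D_t=i\partial_t$ has the symbol $\tau$.

\smallskip
\noindent(2) (Spatial projections) The letters $\lam,\mu,\nu,K$ denote dyadic numbers $\ge1$. We write $\nu\ll\lam$ if $\nu\le2^{-20}\lam$, and $\nu\sim\lam$ if neither $\nu\ll\lam$ nor $\lam\ll\nu$. Fix an even $\chi\in C_0^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $P_{\le\lam}=\chi(|\nabla|/\lam)=1-P_{>\lam}$, $P_1=P_{\le1}$, and $P_\lam=P_{\le\lam}-P_{\le\lam/2}$ for $\lam\ge2$. We abbreviate $u_\lam=P_\lam u$.

\smallskip
\noindent(3) (Temporal projections) Let $S_{\le d}=\chi(D_t/d)=1-S_{>d}$ and
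$$
d_\lam=2^{-14}\lam^2,\qquad u_\lam^\flat=S_{\le\lam^2/16}u_\lam,\qquad u_\lam^\sharp=u_\lam-u_\lam^\flat.
$$

\noindent(4) (Damping) We work with $v=e^{-t}u$, for which the first equation of \eqref{Z} reads $Lv=nv$ with $L=i\partial_t+\Delta+i$. The inverse
$$
\cR F(t)=-i\int_{-\infty}^te^{-(t-t')}e^{i(t-t')\Delta}F(t')\,dt'
$$
of $L$ has the bounded symbol $(\tau-|\xi|^2+i)^{-1}$.

\subsection{Adapted function space}
Let $Q$ run over the unit lattice cubes of $\R^3$, $q$ over the dyadic cubes of side $\lam^{-1}$, and $I$ over the dyadic intervals of length $\lam^{-1}$. For $1\le p,r\le\infty$ we set
$$
\|u\|_{M_\lam^{p,r}}=\Big\|\,\|u\|_{L_t^r(I;L_x^2(q))}\Big\|_{\ell_Q^p\,\ell_I^r\,\ell_{q\subset Q}^p},
$$
where the sum in $q$ is taken first and the sum in $Q$ last. The dual of $M_\lam^{4,2}$ is $M_\lam^{4/3,2}$.

\begin{lem}\label{M}
The following hold uniformly in $\lam$.

{\rm (i)} Space-time translations are uniformly bounded on $M_\lam^{p,r}$, and hence so are convolutions with measures of bounded mass. The norms of $M_\lam^{p,r}$ and $M_\nu^{p,r}$ are equivalent if $\nu\sim\lam$.

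{\rm (ii)} We have $\|u\|_{M_\lam^{4,2}}\le\|u\|\le\|u\|_{M_\lam^{4/3,2}}$ and
$$
\|P_{\le\nu}u\|_{M_\lam^{4,2}}\les(\nu/\lam)^{\frac34}\|u\|,\qquad \|P_{\le\nu}F\|\les(\nu/\lam)^{\frac34}\|F\|_{M_\lam^{4/3,2}}.
$$

{\rm (iii)} If $u$ has spatial frequencies $\les\lam$, $\frac1p=\frac1{p_1}+\frac1{p_2}$ and $\frac1r=\frac1{r_1}+\frac1{r_2}$, then for every $g$
$$
\|gu\|_{M_\lam^{p,r}}\les\lam^{\frac32}\|g\|_{M_\lam^{p_1,r_1}}\|u\|_{M_\lam^{p_2,r_2}}.
$$

{\rm (iv)} For disjoint time intervals $J$ we have $\sum_J\|\one_JF\|_{M_\lam^{4/3,2}}^2\le\|F\|_{M_\lam^{4/3,2}}^2$.
\end{lem}

\begin{proof}
Part (i) holds because a translate of any of the sets $Q,I,q$ meets boundedly many sets of the same kind and of comparable size. The first part of (ii) is the nesting of $\ell^p$ spaces. H\"older's and Minkowski's inequalities give $\|u\|_{M_\lam^{4,2}}\le\lam^{-3/4}\|u\|_{L_t^2L_x^4}$, and the rest of (ii) follows from Bernstein's inequality and duality. For (iii) we use H\"older's inequality and the Sobolev bound
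$$
\|u(t)\|_{L^\infty(q)}\les\lam^{\frac32}\sum_{|\alpha|\le2}\|\lam^{-|\alpha|}\partial_x^\alpha u(t)\|_{L^2(q)}.
$$
Here $\lam^{-|\alpha|}\partial_x^\alpha$ acts on $u$ by convolution with a measure of bounded mass, so (i) applies. Part (iv) is Minkowski's inequality, since all exponents are at most $2$.
\end{proof}

For the Schr\"odinger component we define
$$
\|u\|_{X_\lam}=\|u\|_{L_t^\infty L_x^2}+\|u\|+\|u\|_{L_t^4L_x^3}+\lam\|u\|_{M_\lam^{4,2}}+\|(\lam^2+|D_t|)^{-\frac12}Lu\|.
$$
For the potential we define $\|V\|_W=\sup_\nu\|V\|_{M_\nu^{2,\infty}}$ and
$$
\|V\|_{Y_\mu}=\|V\|_W+\mu^{-1}\|\partial_tV\|_W,\qquad \|V\|_{\tY_\mu}=\|V\|_W+\mu\|S_{>d_\mu}V\|_W.
$$
Then $\|V\|_{L_t^\infty L_x^2}\le\|V\|_W\le\|V\|_{L_x^2L_t^\infty}$. Since the kernel of $\partial_t^{-1}S_{>d}$ has $L^1$ norm $O(d^{-1})$, we also have $\|V\|_{\tY_\mu}\les\|V\|_{Y_\mu}$.

Let $X^s$ be the Banach space of $u\in C(\R;H^s)$ with
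$$
\|u\|_{X^s}^2=\sum_\lam\lam^{2s}\|u_\lam\|_{X_\lam}^2<\infty.
$$
The spaces $Y^l\subset C(\R;H^l)\cap C^1(\R;H^{l-1})$ and $\tY^l\subset L_t^\infty H^l$ are built from $Y_\mu$ and $\tY_\mu$ in the same way. For a compact interval $J$, $X^s(J)$ and $Y^l(J)$ are the spaces of restrictions to $J$. Multiplication by a fixed $C_0^\infty$ function of $t$ is bounded on $X_\lam$, uniformly in $\lam$.

Plancherel's theorem gives the modulation bounds
\begin{align}
\|u_\lam^\flat\|&\les\min\big\{\lam^{-1}\|u_\lam\|_{X_\lam},\ \lam^{-2}\|Lu_\lam\|\big\}\qquad(\lam\ge2),\label{mod1}\\
\|S_{>d_\lam}u_\nu\|&\les\min\big\{\lam^{-1}\|u_\nu\|_{X_\nu},\ \lam^{-2}\|Lu_\nu\|\big\}\qquad(\nu\ll\lam).\label{mod2}
\end{align}

We use the $U^p$--$V^p$ theory only through the following consequence of the embedding $V^2\subset U^4$ in \cite{hhk} and of the Strichartz estimate. If $g:[a,b]\to L^2(\R^3)$ is continuous, then
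\begin{equation}\label{transfer}
\|e^{it\Delta}g(t)\|_{L^4([a,b];L_x^3)}\les\inf_t\|g(t)\|_{L^2}+\sup_{t_0<\dots<t_m}\Big(\sum_j\|g(t_j)-g(t_{j-1})\|_{L^2}^2\Big)^{\frac12}.
\end{equation}

\section{Localized linear and bilinear estimates}

\subsection{Schr\"odinger estimates}
Let $Z^p=\ell_Q^pL_t^2L_x^p(Q)$, so that $Z^2=L_{t,x}^2$. Choose a real $\varphi\in C_0^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\varphi(\cdot-j)^2=1$, and set $\Gamma_j=\varphi(D_t/\lam-j)$. The next lemma is the key estimate.

\begin{lem}\label{band}
If $\lam\ge2^6$ and $\lam/16\le j\le16\lam$, then $\|\Gamma_j\cR F\|_{Z^4}\les\lam^{-\frac12}\|F\|_{Z^{4/3}}$.
\end{lem}

\begin{proof}
As in \cite{krs} we use an analytic family. Let $k=k(\tau)=\sqrt{\tau+i}$ with ${\rm Im}\,k>0$. On the support of $\Gamma_j$ both $|k|$ and $({\rm Im}\,k)^{-1}$ are comparable to $\lam$. For $|{\rm Re}\,z|\le1$ let $A_z$ be the convolution with
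$$
K_z(t,x)=\frac{z+1}{2\pi}\,|x|^{z-1}\int\varphi(\tau/\lam-j)\,e^{ik(\tau)|x|-it\tau}\,d\tau.
$$
The functions $|x|^{z-1}e^{ik|x|}$ are dominated by one integrable function of $x$. Hence $A_z$ is analytic and of admissible growth, and $A_0=-4\pi\Gamma_j\cR$.

The symbol of $A_z$ is $\varphi(\tau/\lam-j)$ times
\begin{align*}
&\frac{4\pi(z+1)}{|\xi|}\int_0^\infty r^ze^{ikr}\sin(|\xi|r)\,dr\\
&\qquad=\frac{2\pi\Gamma(z+2)}{i|\xi|}\Big[\big(-i(k+|\xi|)\big)^{-z-1}-\big(-i(k-|\xi|)\big)^{-z-1}\Big].
\end{align*}
Let $z=-1+iy$. Then $|\Gamma(z+2)|\le1$, and both powers are bounded by $e^{\pi|y|/2}$. If $|\xi|\le|k|/2$, their difference is $O(|y|e^{\pi|y|/2}|\xi|/|k|)$ by the mean value theorem. Therefore
\begin{equation}\label{end2}
\|A_z\|_{Z^2\to Z^2}\les e^{2|y|}\lam^{-1}.
\end{equation}

Now let $z=1+iy$. Put $\beta=\frac12\sqrt{\lam/j}\in[\frac18,2]$ and $g(\sigma)=k(\lam j+\lam\sigma)-\beta\sigma$. For $|\sigma|\le1$ we have $k=\sqrt{\lam j}\,(1+O(\lam^{-1}))$. Thus
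$$
g'=\frac\lam{2k}-\beta=O(\lam^{-1}),\qquad g''=-\frac{\lam^2}{4k^3}=O(\lam^{-1}),\qquad {\rm Im}\,g\gtrsim\lam^{-1}.
$$
It follows that $\varphi(\sigma)e^{i|x|g(\sigma)}$ is bounded in $C^2$, uniformly in $x$. Two integrations by parts yield
$$
|K_z(t,x)|\le|z+1|\,\lam\,\Big|\int\varphi(\sigma)e^{i|x|g(\sigma)}e^{-i\sigma(\lam t-\beta|x|)}\,d\sigma\Big|\les\frac{|z+1|\,\lam}{1+(\lam t-\beta|x|)^2}.
$$
The distance $|x-x'|$ varies by $O(1)$ for $x\in Q$ and $x'\in Q'$. Hence
$$
\int_\R\sup_{x\in Q,\,x'\in Q'}|K_z(t,x-x')|\,dt\les|z+1|
$$
uniformly in $Q,Q'$. Young's inequality in $t$ gives $\|A_z\|_{Z^1\to Z^\infty}\les|z+1|$. Stein's interpolation theorem for mixed norms, applied to this bound and \eqref{end2}, proves the lemma.
\end{proof}

We now resum the bands.

\begin{lem}\label{resum}
For all $\lam$ we have $\|\cR P_\lam F\|_{M_\lam^{4,2}}\les\lam^{-2}\|F\|_{M_\lam^{4/3,2}}$.
\end{lem}

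\begin{proof}
Let $u=\sum_ju_j$, where $u_j$ has temporal frequencies in $[\lam(j-1),\lam(j+1)]$. Take a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]$ and Fourier support in $[-1,1]$, and let $\psi_I(t)=\psi(\lam(t-\inf I))$. Orthogonality in $t$ and H\"older's inequality on $q$ give
$$
\|u\|_{L^2(I\times q)}^2\le\|\psi_Iu\|_{L^2(\R\times q)}^2\les\lam^{-\frac32}\sum_j\int|\psi_I|^2\|u_j(t)\|_{L^4(q)}^2\,dt.
$$
We take the $\ell^2$ norm in $q\subset Q$, sum over $I$, and take the $\ell^2$ norm in $Q$. By Minkowski's inequality and $\sum_I|\psi_I|^2\les1$,
$$
\|u\|_{M_\lam^{4,2}}^2\les\lam^{-\frac32}\sum_j\|u_j\|_{Z^4}^2.
$$
The $\Gamma_j$ are uniformly bounded on $Z^4$, so by duality
$$
\sum_j\|\Gamma_jF\|_{Z^{4/3}}^2\les\lam^{-\frac32}\|F\|_{M_\lam^{4/3,2}}^2.
$$
For $\lam\ge2^6$, these two estimates and Lemma \ref{band} give the required bound for
$$
\sum_{\lam/16\le j\le16\lam}\Gamma_j\cR\,\Gamma_jP_\lam F.
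$$
The remaining part of $\cR P_\lam$ has a symbol of size $O(\lam^{-2})$, and so does all of $\cR P_\lam$ if $\lam<2^6$. For it we use Lemma \ref{M}(ii).
\end{proof}

\begin{prop}\label{schr}
For $F\in L_{t,x}^2$ the function $\cR P_\lam F$ belongs to $C(\R;L^2)$ and
\begin{align}
\|\cR P_\lam F\|_{X_\lam}&\les\lam^{-1}\|F\|_{M_\lam^{4/3,2}},\label{L1}\\
\|\cR P_\lam F\|_{X_\lam}&\les\|F\|.\label{L2}
\end{align}
If $\nu\ge\lam$ and $|\tau-|\xi|^2|\gtrsim\nu^2+|\tau|$ on the Fourier support of $P_\lam F$, then
\begin{equation}\label{L3}
\|\cR P_\lam F\|_{X_\lam}\les\nu^{-1}\|F\|.
\end{equation}
\end{prop}

\begin{proof}
Let $u=\cR P_\lam F$. Its continuity is clear. Let $\|F\|_*$ be the right-hand side of either \eqref{L1} or \eqref{L2}. The identity
$$
\tfrac12\tfrac d{dt}\|u\|_{L_x^2}^2+\|u\|_{L_x^2}^2={\rm Im}\int P_\lam F\,\bar u\,dx
$$
and Lemma \ref{resum} give
\begin{equation}\label{energy}
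\|u\|_{L_t^\infty L_x^2}+\|u\|\les\|F\|_*.
\end{equation}
The symbols of $\cR$ and $\cR^*$ have the same modulus. So by duality \eqref{energy} implies $\lam\|u\|_{M_\lam^{4,2}}\les\|F\|$. Together with Lemma \ref{resum} this controls the $M_\lam^{4,2}$ norm in both cases. The last term of the $X_\lam$ norm is at most $\lam^{-1}\|F\|\le\|F\|_*$.

For the $L_t^4L_x^3$ norm fix $m\in\mathbb Z$, and let $g(t)=e^{t-m}e^{-it\Delta}u(t)$ on $J_m=[m,m+1]$. By \eqref{energy} applied to $\one_JF$, the increment of $g$ over an interval $J\subset J_m$ is $O(\|\one_JF\|_*)$. Lemma \ref{M}(iv) and \eqref{transfer} then give
$$
\|\one_{J_m}u\|_{L_t^4L_x^3}\les\|\one_{J_m}u\|+\|\one_{J_m}F\|_*.
$$
The $\ell_m^2$ norm of the right-hand side is $O(\|F\|_*)$.

Finally, in the situation of \eqref{L3}, Plancherel's theorem and the Cauchy--Schwarz inequality in $\tau$ give $\|u\|\les\nu^{-2}\|F\|$ and $\|u\|_{L_t^\infty L_x^2}\les\nu^{-1}\|F\|$. These bound the $M_\lam^{4,2}$ and $L_t^4L_x^3$ norms, by Lemma \ref{M}(ii) and Bernstein's inequality. For the last term we note that $\lam^2+|\tau|\gtrsim\nu^2$ on the support.
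\end{proof}

\subsection{Wave estimates}

\begin{lem}\label{wave}
If $\Box\phi=G$, then for every $\lam$
$$
\|\one_{[-2,2]}\partial\phi\|_W\les\|\partial\phi(0)\|_{L^2}+\|G\|_{M_\lam^{2,1}}.
$$
\end{lem}

\begin{proof}
We treat $t\ge0$. Fix $\nu$. For a dyadic interval $I\subset[0,2]$ of length $\nu^{-1}$ put $|g|_I^2=\sum_q\|g\|_{L^\infty(I;L^2(q))}^2$, where $q$ runs over all dyadic cubes of side $\nu^{-1}$.

If $G=0$, the local energy inequality gives $\|\partial\phi\|_{L^\infty(I;L^2(q))}\le\|\partial\phi(\inf I)\|_{L^2(3q)}$. Hence
\begin{equation}\label{freeI}
|\partial\phi|_I\les\|\partial\phi(0)\|_{L^2}.
\end{equation}
If we sum only over $q\subset Q$, we may replace the right-hand side by $\|\partial\phi(0)\|_{L^2(7Q)}$. This proves the lemma for $G=0$.

Now let the data vanish. On $[0,2]\times Q$ the solution depends only on the values of $G$ in $[0,2]\times5Q$. By the triangle inequality it thus suffices to show the following. If $G$ is supported in $J\times\R^3$, where $J$ is a dyadic interval of length $\lam^{-1}$, then
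$$
|\partial\phi|_I^2\les A^2:=\sum_{q'}\|G\|_{L^1(J;L^2(q'))}^2,
$$
where $q'$ runs over the dyadic cubes of side $\lam^{-1}$.

Let $\phi_{q'}=\Box^{-1}(\one_{q'}G)$. By Duhamel's formula and \eqref{freeI}, both $|\partial\phi_{q'}|_I$ and $\|\partial\phi_{q'}\|_{L_t^\infty L_x^2}$ are $O(\|G\|_{L^1(J;L^2(q'))})$. For $t\in J$ the function $\phi_{q'}(t)$ is supported in $3q'$, and these cubes have bounded overlap. Therefore
$$
|\one_J\partial\phi|_I+\|\partial\phi(\sup J)\|_{L^2}\les A.
$$
After $J$ the wave is free, and \eqref{freeI} applies.
\end{proof}

We apply this to $P_\mu n_L$, and for $\mu=1$ we also use $\sup_{|t|\le2}|g|\le|g(0)|+\int_{-2}^2|\partial_tg|\,dt$. The result is
\begin{equation}\label{nL}
\|\chi(t)n_L\|_{Y^l}\les\|n_0\|_{H^l}+\|n_1\|_{H^{l-1}}.
\end{equation}

\subsection{Bilinear estimates}

\begin{lem}\label{L2bil}
We have
\begin{align}
\|u_\lam\bar v_\nu\|&\les\min(\lam,\nu)^{\frac12}\|u_\lam\|_{X_\lam}\|v_\nu\|_{X_\nu},\label{uu}\\
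\|V_\mu u_\nu\|&\les\min(\mu,\nu)^{\frac12}\|V_\mu\|_W\,\nu\|u_\nu\|_{M_\nu^{4,2}}.\label{Vu}
\end{align}
\end{lem}

\begin{proof}
For \eqref{uu} put the higher frequency in $L_t^4L_x^3$ and the lower one in $L_t^4L_x^6$. For \eqref{Vu}, Lemma \ref{M}(iii) gives the bound $\nu^{3/2}\|V_\mu\|_{M_\nu^{4,\infty}}\|u_\nu\|_{M_\nu^{4,2}}$. This suffices if $\nu\le\mu$. If $\mu<\nu$, Bernstein's inequality gives $\|V_\mu\|_{M_\nu^{\infty,\infty}}\les(\mu/\nu)^{3/2}\|V_\mu\|_W$. Hence $\|V_\mu\|_{M_\nu^{4,\infty}}\les(\mu/\nu)^{3/4}\|V_\mu\|_W$, which is more than enough.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

We solve a fixed point problem for $v=e^{-t}u$ alone. Let
\begin{gather*}
\cE f=\chi(t)e^{-t}e^{it\Delta}f,\qquad \cD F=\cR F-\cE[(\cR F)(0)],\\
\cB(v,w)=\chi(t)\Delta\Box^{-1}\big(\chi(t)e^{2t}\,{\rm Re}\,v\bar w\big),\qquad N[v]=\chi(t)n_L+\cB(v,v).
\end{gather*}
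On $(-1,1)$ the function $\cE f+\cD F$ solves $Lv=F$ with $v(0)=f$, and $N[v]$ solves the wave equation in \eqref{Z}. Since $\cE f=\cR(i\chi'e^{-t}e^{it\Delta}f)$, the estimate \eqref{L2} shows that $\|\cE f\|_{X^s}\les\|f\|_{H^s}$. Set
$$
\cJ_l=[-l-1,l+1]\quad(l>-\tfrac12),\qquad \cJ_{-1/2}=(-\tfrac12,\tfrac12).
$$

\begin{prop}\label{nonlinear}
Let $l\ge-\frac12$.

{\rm (i)} If $\gam\ge0$ and $r,r-\gam\in\cJ_l$, then
$$
\|\cR(Vu)\|_{X^{r-\gam}}\les\|V\|_{\tY^{l-\gam}}\|u\|_{X^r}.
$$

{\rm (ii)} If $l\le s$, $l+\frac12\le2s$ and $(s,l)\ne(\frac12,\frac12)$, then
$$
\|\cB(v,w)\|_{Y^l}\les\|v\|_{X^s}\|w\|_{X^s}.
$$

{\rm (iii)} For $K\ge2^{30}$,
$$
\|P_{>K^2}\cB(v,w)\|_{Y^{-1/2}}\les\|P_{>K}v\|_{X^0}\|P_{>K}w\|_{X^0}+K^{-\frac12}\|v\|_{X^0}\|w\|_{X^0}.
$$
\end{prop}

By (i), the limit $Vu=\lim_{K\to\infty}P_{\le K}V\,P_{\le K}u$ exists in $\mathcal S'$ for $V\in Y^{-1/2}$ and $u\in X^0$. This product is local in time.

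To handle large data we switch off the low frequencies of the potential after a short time. Put
$$
\cC V=\chi(t/T)P_{\le K^2}V+P_{>K^2}V,\qquad |V|_l=\|P_{>K^2}V\|_{Y^l}+K^{-\frac12}\|V\|_{Y^l}.
$$
Then $\cC V=V$ on $[-T,T]$, and $|V|_l\to0$ as $K\to\infty$ for each $V\in Y^l$. By Bernstein's inequality,
\begin{equation}\label{low}
\|\chi(t/T)(P_{\le K^2}V)u\|_{L_t^2H^r}\le C_KT^{\frac12}\|V\|_{Y^l}\|u\|_{X^r}.
\end{equation}
So \eqref{L2} and Proposition \ref{nonlinear}(i) give, for $r\in\cJ_l$ and $T\le T_0(K,r,l)$,
\begin{equation}\label{small}
\|\cD((\cC V)u)\|_{X^r}\les|V|_l\|u\|_{X^r}.
\end{equation}

Let $\de=c_0/R$ with a small absolute constant $c_0$. Consider data with $\|\bd\|_{\cH^{0,-1/2}}<R$ and $\|P_{>K}\bd\|_{\cH^{0,-1/2}}<\de^2$. These conditions are open, and every datum satisfies them for some $R,K$. After increasing $K$ we may assume that $K\ge2^{30}$ and $K^{-1/2}R^2\le\de^2$. Fix $T\le1$ as in \eqref{small} with $(r,l)=(0,-\frac12)$, and define
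$$
\Phi(v)=\cE u_0+\cD\big((\cC N[v])v\big)\qquad\mbox{on}\quad B=\{v\in X^0:\|v-\cE u_0\|_{X^0}\le\de\}.
$$
For $v\in B$ we have $\|v\|_{X^0}\les R$ and $\|P_{>K}v\|_{X^0}\les\de$. By \eqref{nL} and Proposition \ref{nonlinear}(ii), (iii), it follows that for $v,w\in B$
$$
|N[v]|_{-1/2}\les\de^2,\qquad |N[v]-N[w]|_{-1/2}=|\cB(v+w,v-w)|_{-1/2}\les\de\|v-w\|_{X^0}.
$$
Hence \eqref{small} yields
$$
\|\Phi(v)-\cE u_0\|_{X^0}\les\de^2R,\qquad \|\Phi(v)-\Phi(w)\|_{X^0}\les(\de^2+\de R)\|v-w\|_{X^0}.
$$
For small $c_0$ the map $\Phi$ is a contraction of $B$. Its fixed point gives the solution $(u,n)=(e^tv,N[v])$ on $[-T,T]$. Since $\Phi$ is a polynomial in $(v,\bd)$, the implicit function theorem shows that $v$ depends real-analytically on $\bd$.

For uniqueness, take two solutions in the stated class with the same data, and let $v_1,v_2\in X^0$ extend $e^{-t}u_1,e^{-t}u_2$. Choose new parameters $K$ and $T'\le T$ in $\cC$. Let $w\in X^0$ be any extension of the restriction of $v_1-v_2$ to $[-T',T']$. On that interval
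$$
v_1-v_2=\cD\big((\cC N[v_1])w+(\cC\cB(v_1+v_2,w))v_2\big).
$$
Take $K$ large and then $T'$ small, depending only on $v_1,v_2$ and the data. By \eqref{small} and Proposition \ref{nonlinear}(iii), the right-hand side then has $X^0$ norm at most $\frac12\|w\|_{X^0}$. Taking the infimum over $w$, we get $v_1=v_2$ near $t=0$. By time translation and continuity, the set of times in $(-T,T)$ at which the two solutions have the same Cauchy data is open and closed. This proves Theorem \ref{main}.

\subsection{Proof of Proposition \ref{nonlinear}}
We use the following dyadic estimates, which are proved in the next section.

\begin{lem}\label{dyadic}
With $m(\lam,\nu)=\min(\lam,\nu)^{1/2}/\max(\lam,\nu)$ we have
\begin{align}
\|\cR P_\lam(V_\mu u_\nu)\|_{X_\lam}&\les m(\lam,\nu)\|V_\mu\|_{\tY_\mu}\|u_\nu\|_{X_\nu},\label{dS}\\
\|\one_{[-2,2]}\partial\,\Box^{-1}(u_\lam\bar v_\nu)\|_W&\les m(\lam,\nu)\|u_\lam\|_{X_\lam}\|v_\nu\|_{X_\nu}.\label{dW}
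\end{align}
\end{lem}

In a nonzero interaction the two largest frequencies are comparable. Suppose that, after the Sobolev weights are inserted, a dyadic bilinear estimate has the constant $\lam_{\max}^{-\alpha}\lam_{\min}^\beta$. We call the pair $(\alpha,\beta)$ \emph{good} if
$$
\alpha\ge0,\qquad \alpha\ge\beta,\qquad (\alpha,\beta)\ne(0,0).
$$
For a good pair the constant is square summable over $\lam_{\min}\le\lam_{\max}$, uniformly in $\lam_{\max}$. The Cauchy--Schwarz inequality then sums the dyadic estimates from $\ell^2\times\ell^2$ to $\ell^2$.

For (i) we use \eqref{dS}. The cases $\mu\les\lam\sim\nu$, $\nu\ll\lam$ and $\lam\ll\nu$ give the pairs
$$
(\gam+\tfrac12,\ \gam-l),\qquad (l+1-r,\ \tfrac12-r),\qquad (l+1+r-\gam,\ \tfrac12+r-\gam),
$$
which are good.

For (ii) we absorb $\chi(t)e^{2t}$ into one of the factors. Then \eqref{dW} gives
$$
\|P_\mu\cB(v_\lam,w_\nu)\|_{Y_\mu}\les\mu\,m(\lam,\nu)\|v_\lam\|_{X_\lam}\|w_\nu\|_{X_\nu}.
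$$
The cases $\mu\les\lam\sim\nu$ and $\lam\not\sim\nu$ give the good pairs $(2s+\frac12,l+1)$ and $(s-l,\frac12-s)$.

For (iii), part (ii) takes care of $\cB(P_{>K}v,P_{>K}w)$. In the other terms one input has frequency $\nu\le2K$, while the output has frequency $\mu\gtrsim K^2$. The constant is then $(\nu/\mu)^{1/2}$, whose $\ell_\nu^2$ norm is $O(K^{-1/2})$. \qed

\section{Proof of Lemma \ref{dyadic}}

\subsection{Proof of \eqref{dS}}
Write $V=V_\mu$, $u=u_\nu$, and normalize $\|V\|_{\tY_\mu}=\|u\|_{X_\nu}=1$. By Lemma \ref{M}(iii), every function $V'$ satisfies
\begin{equation}\label{basic}
\|V'u\|\le\|V'u\|_{M_\nu^{4/3,2}}\les\nu^{\frac12}\|V'\|_W.
\end{equation}
Let $V^\ell=S_{\le d_\mu}V$ and $V^h=V-V^\ell$, so that $\|V^\ell\|_W\les1$ and $\|V^h\|_W\le\mu^{-1}$. If $\lam\not\sim\nu$, we may assume that $\mu$ is within a factor $4$ of $\max(\lam,\nu)$. Then $V^\ell$ has temporal frequencies $|\tau|\le2^{-9}\max(\lam,\nu)^2$.

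\medskip
\paragraph{(i) The case $\lam\sim\nu$}
This case contains all resonant interactions. By \eqref{L1} and \eqref{basic} the contribution is $O(\lam^{-1/2})$.

\medskip
\paragraph{(ii) The case $\nu\ll\lam$}
We decompose
$$
Vu=V^hu+V^\ell S_{\le d_\lam}u+V^\ell S_{>d_\lam}u.
$$
The first term contributes $O(\lam^{-1}\nu^{1/2})$ by \eqref{L2} and \eqref{basic}. The second has temporal frequencies $|\tau|\le2^{-8}\lam^2$, while $|\xi|^2\ge\lam^2/4$ on the support of $P_\lam$. So \eqref{L3} and \eqref{basic} give the same bound. For the third we use \eqref{L1}, Lemma \ref{M}(iii) at the scale $\lam$, Lemma \ref{M}(ii) and \eqref{mod2}:
$$
\lam^{-1}\|V^\ell S_{>d_\lam}u\|_{M_\lam^{4/3,2}}\les\lam^{\frac12}(\nu/\lam)^{\frac34}\|S_{>d_\lam}u\|\les\lam^{-\frac54}\nu^{\frac34}\le\lam^{-1}\nu^{\frac12}.
$$

\paragraph{(iii) The case $\lam\ll\nu$}
Now we decompose
$$
Vu=V^hu+V^\ell u^\sharp+V^\ell u^\flat.
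$$
By Lemma \ref{M}(ii) and \eqref{basic},
$$
\|P_{\le2\lam}(V'u)\|\les(\lam/\nu)^{\frac34}\nu^{\frac12}\|V'\|_W\le\lam^{\frac12}\|V'\|_W,
$$
and the same holds for $u^\sharp$. Hence the first term contributes $O(\nu^{-1}\lam^{1/2})$ by \eqref{L2}. The second has temporal frequencies $|\tau|\ge\nu^2/32$, so \eqref{L3} gives the same bound. For the third, Lemma \ref{M}(iii) shows that for every $w$
$$
\Big|\iint V^\ell u^\flat\,\overline{P_{\le2\lam}w}\,dxdt\Big|\le\|u^\flat\|\,\|V^\ell\,\overline{P_{\le2\lam}w}\|\les\lam^{\frac32}\|u^\flat\|\,\|w\|_{M_\lam^{4,2}}.
$$
By duality, \eqref{L1} and \eqref{mod1}, its contribution is also $O(\nu^{-1}\lam^{1/2})$.

\subsection{Proof of \eqref{dW}}\label{sec-dW}
We may assume that $\nu\le\lam$ and $\|u_\lam\|_{X_\lam}=\|v_\nu\|_{X_\nu}=1$. Let $G=u_\lam\bar v_\nu$. If $\nu\sim\lam$, then $\|G\|_{M_\lam^{2,1}}\les\lam^{-1/2}$ by Lemma \ref{M}(iii), and Lemma \ref{wave} applies.

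Let $\nu\ll\lam$ and $d=d_\lam$. The product of $u_\lam^\sharp$ and $\overline{S_{\le d}v_\nu}$ has no temporal frequency in $[-2d,2d]$. Therefore
\begin{equation}\label{split}
G=S_{\le d}(u_\lam^\flat\bar v_\nu)+S_{\le d}\big(u_\lam^\sharp\,\overline{S_{>d}v_\nu}\big)+S_{>d}G.
\end{equation}
By Lemma \ref{M},
\begin{equation}\label{two}
\begin{aligned}
\|u_\lam^\flat\bar v_\nu\|_{M_\nu^{2,1}}&\les\nu^{\frac12}\|u_\lam^\flat\|\,\|v_\nu\|_{X_\nu},\\
\|u_\lam^\sharp\,\overline{S_{>d}v_\nu}\|_{M_\lam^{2,1}}&\les\lam^{\frac12}(\nu/\lam)^{\frac34}\|u_\lam\|_{X_\lam}\|S_{>d}v_\nu\|\le\nu^{\frac12}\|u_\lam\|_{X_\lam}\|S_{>d}v_\nu\|.
\end{aligned}
\end{equation}
Both are $O(\lam^{-1}\nu^{1/2})$ by \eqref{mod1} and \eqref{mod2}. So Lemma \ref{wave} handles the first two terms of \eqref{split}.

On the Fourier support of the last term we have $|\tau|\ge d\ge2|\xi|$. Let $\phi^h$ be obtained from $S_{>d}G$ by the multiplier $(|\xi|^2-\tau^2)^{-1}$. The Cauchy--Schwarz inequality in $\tau$ and \eqref{uu} give
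$$
\|\partial\phi^h\|_{L_x^2L_t^\infty}\les d^{-\frac12}\|\partial_t\partial\phi^h\|\les\lam^{-1}\|G\|\les\lam^{-1}\nu^{\frac12}.
$$
The difference $\phi^h-\Box^{-1}S_{>d}G$ is the free wave with the data of $\phi^h$ at $t=0$. One more application of Lemma \ref{wave} finishes the proof. \qed

\section{Persistence of regularity}

In this section we prove Theorem \ref{range}(i). We improve the two components of the critical solution in turn.

\subsection{The linear Schr\"odinger equation}

\begin{lem}\label{lin1}
Let $l\ge-\frac12$, $0\le s\in\cJ_l$, and let $J\ni0$ be a compact interval. For $V\in Y^l$ and $f\in H^s$ the problem
\begin{equation}\label{lin}
Lv=Vv\quad\mbox{on }J,\qquad v(0)=f,
\end{equation}
has a solution $v\in X^s$, unique in $X^0(J)$. Locally in $(V,f)$ it can be chosen to depend analytically on $(V,f)$.
\end{lem}

\begin{proof}
Choose $K$ so that $|V|_l$ is small. By Lemma \ref{M}(i) it is then small for all time translates of $V$. By \eqref{small} and a Neumann series we can solve the equation near any initial time, on an interval of fixed length. Uniqueness follows as in Section \ref{sec-main}. We finish by gluing finitely many such solutions with a partition of unity in $t$.
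\end{proof}

For larger $s$ we introduce $r$ and $\gam=s-r$, where
\begin{equation}\label{rg}
r=\begin{cases}l+1&\mbox{if }\ l>-\frac12,\ \ l+1<s\le l+2,\\ (2s+3)/12&\mbox{if }\ l=-\frac12,\ \ \frac12<s<\frac32.\end{cases}
\end{equation}
In both cases $0<\gam\le1$ and $r,r-\gam\in\cJ_l$, and
\begin{equation}\label{rg2}
r>\tfrac14,\qquad r\ne\tfrac12,\qquad l+\gam\le\min(r,2r-\tfrac12).
\end{equation}
Let $\cY$ be the space with the norm $\|V\|_{\cY}=\|V\|_{Y^l}+\|\Box V\|_{L_t^2H^{l+\gam-2}}$.

\begin{lem}\label{lin2}
Let $s,l,r,\gam$ be as in \eqref{rg}. For $(V,f)\in\cY\times H^s$ the solution of \eqref{lin} belongs to $C(J;H^s)$ and depends analytically on $(V,f)$.
\end{lem}

\begin{proof}
Let $\de_hg=g(\cdot+h)-g$ be the difference in time. For a norm $B$ put
$$
[g]_B^2=\int_\R\|\de_hg\|_B^2\,\frac{dh}{|h|^{1+2\gam}}.
$$
If $\gam=1$ we put $[g]_B=\|\partial_tg\|_B$ instead, and read $\partial_t$ for $\de_h$ below. A bound $\|\de_hg\|_B\le\min(1,d|h|)$ implies $[g]_B\les d^\gam$. We work in the space $\cX\subset C(\R;H^s)$ with the norm
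$$
\|u\|_\cX=\|u\|_{X^r}+[u]_{X^{r-\gam}}+\Big(\sum_\lam\lam^{2s}\|u_\lam\|_{L_t^\infty L_x^2}^2\Big)^{\frac12}.
$$
By \eqref{L2} we have $\|\de_h\cE f_\lam\|_{X_\lam}\les\min(1,\lam^2|h|)\|f_\lam\|_{L^2}$. Thus $\cE$ is bounded from $H^s$ to $\cX$.

We first estimate the potential. Clearly $[V_\mu]_W\les\mu^\gam\|V_\mu\|_{Y_\mu}$. For $\mu\ge2^{20}$ the function $g=S_{>d_\mu}V_\mu$ has Fourier support in $|\tau|\ge d_\mu\ge2|\xi|$. So the Cauchy--Schwarz inequality in $\tau$ gives
$$
\|\de_hg\|_{L_x^2L_t^\infty}\les d_\mu^{-\frac32}\min(1,d_\mu|h|)\|\Box V_\mu\|.
$$
Hence $\mu^{l-\gam+1}[g]_W\les\mu^{l+\gam-2}\|\Box V_\mu\|$, and therefore $[V]_{\tY^{l-\gam}}\les\|V\|_\cY$.

Next let $w=\cR(Vu)$. We have $\de_h(Vu)=V(\cdot+h)\de_hu+(\de_hV)u$. Proposition \ref{nonlinear}(i) gives
$$
\|w\|_{X^r}+[w]_{X^{r-\gam}}\les\|V\|_{Y^l}\|u\|_\cX+\|V\|_\cY\|u\|_{X^r}.
$$
For the last part of the $\cX$ norm let $\lam\ge2$. The function $w_\lam^\sharp$ is an average of $-\de_hw_\lam$ against a Schwartz kernel of width $\lam^{-2}$. Thus
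$$
\lam^s\|w_\lam^\sharp\|_{L_t^\infty L_x^2}\les\lam^{s-2\gam}[w_\lam]_{X_\lam}=\lam^{r-\gam}[w_\lam]_{X_\lam}.
$$
On the Fourier support of $w_\lam^\flat$ the operator $\cR$ is given by a kernel of $L^1$ norm $O(\lam^{-2})$. Hence, by Bernstein's inequality,
$$
\|w_\lam^\flat\|_{L_t^\infty L_x^2}\les\lam^{-2}\sum_{\mu,\nu}\min(\lam,\mu,\nu)^{\frac32}\|V_\mu\|_{L_t^\infty L_x^2}\|u_\nu\|_{L_t^\infty L_x^2},
$$
where the sum is over interacting frequencies. With the weight $\lam^s\mu^{-l}\nu^{-s}$ we obtain the pairs
$$
(2,\tfrac32-l),\qquad (l+2-s,\tfrac32-s),\qquad (l+s,s-\tfrac12),
$$
which are good. We conclude that
\begin{equation}\label{strong}
\|\cR(Vu)\|_\cX\les\|V\|_{Y^l}\|u\|_\cX+\|V\|_\cY\|u\|_{X^r}.
\end{equation}

We apply \eqref{strong} to $P_{>K^2}V$. For $V'=\chi(t/T)P_{\le K^2}V$ we repeat its proof, using \eqref{L2} and \eqref{low} for $V'u$ and $V'(\cdot+h)\de_hu$. The remaining terms only involve the weaker norm of $u$, because
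$$
\|(\de_hV')u\|_{L_t^2H^{r-\gam}}\le C\min(1,|h|)\|u\|_{X^r},\qquad \sum_\lam\lam^{2s-4}\|P_\lam(V'u)\|_{L_t^\infty L_x^2}^2\le C\|u\|_{X^r}^2,
$$
with $C=C(K,T,\|V\|_{Y^l})$. So for $K$ large and then $T$ small, the operator $Au=\cD((\cC V)u)$ satisfies
$$
\|Au\|_{X^r}\le\tfrac14\|u\|_{X^r},\qquad \|Au\|_\cX\le\tfrac14\|u\|_\cX+C_1\|u\|_{X^r},
$$
where $C_1=C_1(K,T,\|V\|_\cY)$. It is therefore a contraction for the norm $\|u\|_\cX+4C_1\|u\|_{X^r}$, and we conclude as in Lemma \ref{lin1}.
\end{proof}

We shall verify the hypothesis $V\in\cY$ by means of the product estimate
\begin{equation}\label{prod}
\|u\bar v\|_{L_t^2H^\rho}\les\|u\|_{X^r}\|v\|_{X^r},\qquad \|Vv\|_{L_t^2H^\rho}\les\|V\|_{Y^r}\|v\|_{X^r}.
\end{equation}
It holds whenever $r>\frac14$, $r\ne\frac12$ and $\rho\le\min(r,2r-\frac12)$. Indeed, Lemma \ref{L2bil} leads to the good pairs $(r-\rho,\frac12-r)$ and $(2r-\frac12,\rho)$.

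\subsection{Smoothing for the wave equation}

\begin{lem}\label{smooth}
Let $(s,l)$ be admissible with $l\ge s$, so that $s\ge\frac12$. Let $\rho=s$ if $s>\frac12$, and $\rho=0$ if $s=l=\frac12$. Then $\cB$ is a bounded bilinear map from $\{v\in X^s:Lv\in L_t^2H^\rho\}$ to $C(\R;H^l)\cap C^1(\R;H^{l-1})$.
\end{lem}

\begin{proof}
Inputs of comparable frequencies give the good pair $(2s+\frac12,l+1)$, as before. So let $G=u_\lam\bar v_\nu$ with $\nu\ll\lam$ and $\lam$ large, and use the notation of Section \ref{sec-dW}. In the norm of $L_t^\infty L_x^2$, each time derivative of $\phi^h$ is worth at least a constant times $d$. Since $\partial_t^2\phi^h=S_{>d}G+\Delta\phi^h$ and $\lam/d$ is small, we get
$$
\|\partial\phi^h\|_{L_t^\infty L_x^2}\les d^{-1}\|G\|_{L_t^\infty L_x^2}.
$$
In \eqref{two} we now use the second bounds of \eqref{mod1} and \eqref{mod2}. Altogether,
\begin{align*}
\|\one_{[-2,2]}\partial\,\Box^{-1}G\|_{L_t^\infty L_x^2}\les\lam^{-2}\Big(&\nu^{\frac32}\|u_\lam\|_{X_\lam}\|v_\nu\|_{X_\nu}\\
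&+\nu^{\frac12}\|Lu_\lam\|\,\|v_\nu\|_{X_\nu}+\nu^{\frac12}\|u_\lam\|_{X_\lam}\|Lv_\nu\|\Big).
\end{align*}
This has to be multiplied by $\lam^{l+1}$. If $s>\frac12$, all three terms are covered by the good pair $(s+1-l,\frac32-s)$. If $s=l=\frac12$, they give the good pairs $(1,1)$, $(\frac12,0)$ and $(1,\frac12)$.
\end{proof}

\subsection{Proof of Theorem \ref{range}(i)}
Let $\bd\in\mathcal U\cap\cH^{s,l}$. We construct extensions $v$ and $V$ of $e^{-t}u$ and $n$ from $[-T,T]$ to $\R$, starting from $(v,V)\in X^0\times Y^{-1/2}$. Every step below is analytic in $\bd$ near a given datum. We have two rules.
\begin{enumerate}
\item[(a)] If $V\in Y^m$, Lemma \ref{lin1} provides $v\in X^\sigma$ for every $\sigma\in[0,s]\cap\cJ_m$.
\item[(b)] If $v\in X^\sigma$, Proposition \ref{nonlinear}(ii) provides $V=N[v]\in Y^m$ whenever $-\frac12\le m\le\min(l,\sigma,2\sigma-\frac12)$ and $(\sigma,m)\ne(\frac12,\frac12)$.
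\end{enumerate}
As long as $m+\frac34\le s$, these rules lead from $m$ to $\min(l,m+\frac12)$ by way of $\sigma=m+\frac34$. After finitely many steps we therefore have $v\in X^s$ or $V\in Y^l$.

\medskip
\paragraph{(i) The case $v\in X^s$}
If $l<s$, rule (b) finishes the proof. Let $l\ge s$. Then (b) gives $V\in Y^s$ if $s>\frac12$, and $V\in Y^{1/3}$ if $s=\frac12$. We solve \eqref{lin} with this $V$ on $[-2,2]$ and multiply the solution by $\chi(t)$. By \eqref{prod}, the resulting $v\in X^s$ satisfies $Lv\in L_t^2H^\rho$. Now Lemma \ref{smooth} applies.

\medskip
\paragraph{(ii) The case $V\in Y^l$}
If $s\in\cJ_l$, rule (a) finishes the proof. If $(s,l)$ is as in \eqref{rg}, we get $v\in X^r$ from (a) and replace $V$ by $N[v]\in Y^l$. Then $\Box V$ is the sum of $\chi^2e^{2t}\Delta|v|^2$ and of terms in which a derivative falls on the outer cutoff $\chi(t)$. The former belongs to $L_t^2H^{l+\gam-2}$ by \eqref{rg2} and \eqref{prod}. The latter belong to $L_t^2H^{l-1}$, since our wave estimates hold on all of $[-2,2]$. Hence $V\in\cY$, and Lemma \ref{lin2} applies.

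Only $(s,l)=(\frac12,-\frac12)$ is left. Here (a) gives $v\in X^{5/12}$, so $V$ satisfies the hypothesis of Lemma \ref{lin2} for the pair $(1,-\frac12)$. The solution operator of \eqref{lin} is then bounded on $L^2$ and on $H^1$, and is analytic in $V$ in both operator norms. By interpolation the same is true on $H^{1/2}$. \qed

\section{Nonexistence of a smooth flow}

We finally prove Theorem \ref{range}(ii). Suppose that a $C^2$ extension exists. Its second derivative at $0$, evaluated on smooth data, is given by the quadratic terms of the Picard iteration. Hence, uniformly for small $t>0$,
\begin{align*}
\Big\|\int_0^te^{i(t-t')\Delta}\big(\cos(t'|\nabla|)f\cdot e^{it'\Delta}g\big)\,dt'\Big\|_{H^s}&\les\|f\|_{H^l}\|g\|_{H^s},\\
\Big\|\int_0^t\cos((t-t')|\nabla|)\,\Delta\,{\rm Re}\big(e^{it'\Delta}f\,\overline{e^{it'\Delta}g}\big)\,dt'\Big\|_{H^{l-1}}&\les\|f\|_{H^s}\|g\|_{H^s}
\end{align*}
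for real $f,g\in H^\infty$. For large $\lam$ we take
$$
\widehat f=\one_{\{\lam\le|\xi|\le2\lam\}},\qquad \widehat g=(1+|\xi|^2)^{-s}\one_{\{|\xi|\le\lam/10\}},\qquad t=10^{-2}\lam^{-2}.
$$
Then $\int\widehat g\,d\xi$ is a constant multiple of $\|g\|_{H^s}^2$. On the Fourier side all oscillating factors together have real part at least $\frac12$. Moreover $\widehat f*\widehat g=\int\widehat g\,d\xi$ for $\frac{11}{10}\lam\le|\xi|\le\frac{19}{10}\lam$. The two inequalities thus imply
\begin{equation}\label{nec}
\lam^{s-l-2}\|g\|_{H^s}\les1,\qquad \lam^{l-s-1}\|g\|_{H^s}\les1.
\end{equation}
The norm $\|g\|_{H^s}$ is comparable to $\lam^{3/2-s}$, to $(\log\lam)^{1/2}$ or to $1$, according as $s<\frac32$, $s=\frac32$ or $s>\frac32$. Letting $\lam\to\infty$ in \eqref{nec}, we find in these three cases
$$
-\tfrac12\le l\le2s-\tfrac12,\qquad -\tfrac12<l<\tfrac52,\qquad s-2\le l\le s+1.
$$
This is exactly \eqref{adm}. \qed

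\end{document}
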